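# Finiteness of mod $p$ Galois representations of bounded conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the finiteness conjecture of Khare and Moon for every odd prime $p$: a number field has only finitely many semisimple Galois representations over $\overline{\mathbb F}_p$ of given dimension and conductor. There is no hypothesis on the field, on parity or on self-duality. We use a lifting theorem valid at small primes, and we descend automorphy along non-solvable extensions of CM fields. The descent comes from the connectedness of a Hecke algebra and a converse theorem that needs only cohomological twists.

## 1. Introduction

The finiteness conjectures of Fontaine and Mazur [FM95] have the following mod $p$ counterpart, proposed independently by Khare [Kha00] and Moon [Moo00].

**Conjecture 1.0.1.** *Fix a number field $k$, a prime $p$, an integer $n$ and a non-zero ideal $\mathfrak n\subset O_k$. Up to isomorphism, there are only finitely many continuous semisimple representations*
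$$\bar\rho:G_k\to \mathrm{GL}_n(\overline{\mathbb F}_p)$$
*whose prime-to-$p$ Artin conductor divides $\mathfrak n$.*

Over a fixed finite coefficient field this is Hermite's theorem. The problem is to bound the field of definition.

Work on the Fontaine–Mazur conjecture, such as Pan's [Pan22], studies one residual representation at a time. For odd two-dimensional representations of $G_{\mathbb Q}$, the list of residual representations is supplied by Serre's conjecture [KW09], which also gives Conjecture 1.0.1 in that case. The conjecture is known for solvable images [MT01], and in some small cases through discriminant bounds. For function fields, see [Luo26]. Even two-dimensional representations of $G_{\mathbb Q}$ are already outside these results. Our main result is:

**Theorem 1.0.2.** *Conjecture 1.0.1 holds for every number field $k$, every $n$ and every odd prime $p$.*

**Corollary 1.0.3.** *Let $p$ be odd and let $k$ be a number field.*

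1. *Only finitely many Galois extensions of $k$ are unramified outside $p$ and have as Galois group a simple group of Lie type in characteristic $p$ of given rank.*
2. *Fix $n$, a finite set $S$ of places, and an open subgroup of inertia at each $v\in S$ not above $p$. Consider the representations $G_{k,S}\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ that are unipotent on these subgroups. They have only finitely many semisimplified reductions. Thus finitely many pseudo-deformation rings account for all of them.*

The proof has two steps.

1. From $\bar\rho$ we build a conjugate self-dual representation over a fixed CM field $K$. We lift it to characteristic zero with bounded weight and level, and make the lift automorphic over some extension of $K$.
2. We show that the lift is automorphic over $K$ itself. There are only finitely many cuspidal representations of bounded weight and level over $K$.

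Auxiliary self-dual representations were used to study even representations in [Cal11] and [AC14]. The lifting method is due to Khare and Wintenberger. At small primes our residual images need not be adequate, so we prove a variant of the usual lifting theorem.

The extension in the first step has unbounded degree, so the second step cannot be avoided. It is the following theorem.

**Theorem 1.0.4.** *Let $K'/K$ be a Galois extension of CM fields. Let $r:G_K\to\mathrm{GL}_N(\overline{\mathbb Q}_p)$ satisfy $r^c\cong r^\vee\varepsilon^{1-N}$. If $r|_{G_{K'}}$ is irreducible and automorphic, then $r$ is automorphic.*

To prove it, we first establish non-solvable base change for a large family of cohomological forms. The existence of a base change propagates along congruences, as in Dieulefait's work on $\mathrm{GL}_2$ [Die15]. We show that enough congruences exist by a lattice argument, in the spirit of Mazur's proof that the Hecke algebra is connected [Maz77]. Residual images are controlled by auxiliary primes as in [KW09] and [KLS08].

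We then prove a converse theorem in which this family is the only set of twists. Unlike in [CPS94], the twisting group is larger than $\mathrm{GL}_n$. This gives automorphic induction, and Theorem 1.0.4 follows from Brauer's theorem.

**Remark 1.0.5.** We do not prove Conjecture 1.0.1 for $p=2$. We also do not prove the finiteness conjectures of [FM95]; Corollary 1.0.3 reduces them to a fixed residual representation. We use the standard transfers between unitary groups and $\mathrm{GL}_N$, including [Mok15].

Section 2 contains the lifting theorem and some local results. Section 3 proves base change. Section 4, which is independent of the others, proves the converse theorem. Theorems 1.0.4 and 1.0.2 are proved in Sections 5 and 6.

### Notation

CM fields are totally imaginary, and $E^+$ is the maximal totally real subfield of $E$. We write $\varepsilon$ for the cyclotomic character, of Hodge–Tate weight $-1$. RACSDC means regular algebraic, conjugate self-dual and cuspidal.

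An RACSDC representation $\pi$ of $\mathrm{GL}_N(\mathbb A_E)$ is tempered. For $\iota:\overline{\mathbb Q}_\ell\cong\mathbb C$ it has a Galois representation $r_\pi=r_{\pi,\iota}$, compatible with the local correspondence at all finite places [Car12, Car14]. We call these representations *automorphic*. Weight $0$ means Hodge–Tate weights $0,\dots,N-1$. "Steinberg" includes unramified twists. A representation $r$ is *polarized* if $r^c\cong r^\vee\varepsilon^{1-N}$ through a symmetric pairing.

We quote five results from [BLGGT14].

- **(S)** (Lemma 2.2.2.) Let $E'/E$ be a solvable Galois CM extension. If $r$ is polarized and $r|_{G_{E'}}$ is irreducible, then $r$ is automorphic if and only if $r|_{G_{E'}}$ is.
- **(I)** (Proposition 5.3.2.) An irreducible regular compatible system of $G_L$ is residually irreducible on $G_{L(\zeta_\ell)}$ for a set of $\ell$ of density one.

In the other three, $\ell>2N+2$, $\zeta_\ell\notin E$, and $\bar r_\pi$ is irreducible on $G_{E(\zeta_\ell)}$. The representation $r$ is a regular, polarized, finitely ramified lift of $\bar r_\pi$.

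- **(A)** (Theorem 4.2.1.) If $r$ and $r_\pi$ are potentially diagonalizable, for example Fontaine–Laffaille, then $r$ is automorphic.
- **(M)** (Theorem 2.3.1.) If $r$ and $r_\pi$ are potentially crystalline and lie on a common component of the local lifting ring at every finite place, then $r$ is automorphic.
- **(L)** (Theorem 4.4.1.) Suppose $r_\pi$ is potentially diagonalizable. Let $S$ be a finite set of places of $E^+$, split in $E$, containing the places above $\ell$ and the ramified places. Choose local lifts $\rho_v$ for $v\in S$, regular and potentially diagonalizable above $\ell$. Then $\bar r_\pi$ has an automorphic lift, unramified outside $S$, that lies on a common component with each $\rho_v$.

A local representation with generic Weil–Deligne representation lies on a unique component ([BLGGT14, §1.3], [All16]). Two such points on one component have the same inertial type and monodromy.

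## 2. A lifting theorem at small primes

### 2.1. Good subgroups

Let $V=\overline{\mathbb F}_p^N$. If $p$ is odd, put $M=\mathrm{End}(V)$. If $p=2$, assume $N$ is odd and let $M$ be the trace zero subspace. For a simple eigenvalue $\alpha$ of $\sigma\in\mathrm{GL}(V)$, let $e_{\sigma,\alpha}$ be the equivariant projection onto its eigenline.

**Definition 2.1.1.** A finite group $H\subset\mathrm{GL}(V)$ is *good* if it has a perfect normal subgroup $\mathcal S$, acting irreducibly, such that:

- (a) $H^1(\mathcal S,M)=0$;
- (b) for each non-zero $\mathcal S$-submodule $W\subset M$, some $\sigma\in\mathcal S$ has a simple eigenvalue $\alpha$ with $\mathrm{tr}(e_{\sigma,\alpha}W)\ne0$;
- (c) each coset of $\mathcal S$ in $H$ contains an element with a simple eigenvalue.

We allow $H$ to have quotients of order $p$. Any subgroup of $H$ containing $\mathcal S$ is good, so a good Galois image stays good under solvable base change.

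**Lemma 2.1.2.** *Fix a simply connected semisimple group $\mathbf G=\prod\mathbf G_i$ over $\overline{\mathbb F}_p$ and an irreducible representation $V$. If $p=2$, assume this is the standard representation of $\mathrm{SL}_N$. Let $F_i$ be a Frobenius map of $\mathbf G_i$, possibly permuting simple factors, with parameter $q_i$. Let $\mathcal S$ be the image of $\prod\mathbf G_i^{F_i}$. If all $q_i$ are large enough, then any finite $H\rhd\mathcal S$ that normalizes the image of $\mathbf G$ is good.*

*Proof.* For large $q_i$, the group $\prod\mathbf G_i^{F_i}$ lies in no proper subvariety of $\mathbf G$ of a given bounded degree [LP11, §§2–3]. So $\mathcal S$ and $\mathbf G$ have the same submodules in $V$ and in $M$.

Over a large enough field, simple modules of a finite group of Lie type have no self-extensions ([BNP06]; [Sin93] for the Ree groups). The Künneth formula gives (a).

For (b), choose $\sigma\in\mathcal S$ in a maximal torus so that it separates the weights of $V$. Let $e=v\otimes v^*$ be the projection onto the highest weight line. The lines of $v$ and $v^*$ are fixed by opposite Borel subgroups. Pairs of opposite Borel subgroups are dense among all pairs, so the $\mathbf G$-conjugates of $e$ span $V\otimes V^*$. Hence $\mathrm{tr}(eW)\neq0$.

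For (c), let $h\in H$. The set of $g\in\mathbf G$ for which $hg$ has no simple eigenvalue is closed of bounded degree. We must show that it is proper. Choose $g$ so that $hg$ preserves a Borel subgroup and a maximal torus in it. Let $2\rho^\vee$ be the sum of the positive coroots. For general $z$, the eigenvalue of $hg\cdot 2\rho^\vee(z)$ on the highest weight line is simple. ∎

### 2.2. Patching

Let $E/E^+$ be unramified at all finite places, with $4\mid[E^+:\mathbb Q]$. Let $\pi$ be RACSDC, and suppose the mod $p$ representation $\bar r=\bar r_\pi$ has good image. Let $S$ be a finite set of split places of $E^+$, containing those above $p$ and those where $\pi$ ramifies. Fix a large coefficient ring $\mathcal O$.

For $v\in S$ let $R_v$ be the reduced flat local lifting ring. Above $p$, we take Kisin's ring [Kis08] of lifts that have the Hodge type of $r_\pi$ and become semistable over a fixed large extension. If $p=2$, we fix all determinants to be that of $r_\pi$. Let $C_v$ be the component through $r_\pi$. Let $R$ classify the polarized deformations of $\bar r$, in the sense of [CHT08], that are unramified outside $S$ and lie on $C_v$ for all $v\in S$.

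**Theorem 2.2.1.** *The ring $R$ is finite over $\mathcal O$, and its $\overline{\mathbb Q}_p$-points are automorphic.*

*Proof.* We follow the minimal Taylor–Wiles–Kisin argument of [CHT08] and [Tho17, §4]. The change is in the choice of auxiliary primes.

*Auxiliary primes.* Put $E_j=E(\zeta_{p^j})$. Let $\phi\in H^1(G_{E^+},M(1))$ have non-zero restriction to $G_{E_j}$. We claim that there is $g\in G_{E_j}$ such that $\bar r(g)$ has a simple eigenvalue $\alpha$ with $\mathrm{tr}(e_{\bar r(g),\alpha}\phi(g))\ne0$.

Since $\mathcal S$ is perfect, it lies in $H_j=\bar r(G_{E_j})$. Suppose $\phi$ is non-zero on $G_{E_j}\cap\ker\bar r$. Apply (b) to the span of its values there, lift $\sigma$ to $g$, and if necessary multiply $g$ by an element of this kernel.

Otherwise, (a) shows that $\phi|_{G_{E_j}}$ is a non-zero homomorphism from $H_j/\mathcal S$ to the scalars. Apply (c) to a coset on which it is non-zero. This proves the claim.

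The classes that vanish on $G_{E_j}$ form $H^1(\mathrm{Gal}(E_j/E^+),M^{\mathcal S}(1))$. This space has dimension at most $h^0(E^+,M(1))$. Indeed it is zero for $p=2$, and for odd $p$ the Galois group is abelian with cyclic Sylow $p$-subgroup.

An auxiliary place is a place $v$, split in $E_j$, together with a simple eigenvalue $\alpha_v$ of $\bar r(\mathrm{Frob}_v)$. At $v$ we allow the lifts $s\oplus\chi$, where $\chi$ lifts $\alpha_v$. We require $s$ to be unramified if $p$ is odd, and scalar on inertia if $p=2$. This adds one dimension to the unramified condition. The dual condition is that $\phi$ be unramified with $\mathrm{tr}(e_{\alpha_v}\phi(\mathrm{Frob}_v))=0$.

By Chebotarev's theorem there are sets $Q_j$ of such places, of constant size $q$, for which the dual Selmer group has dimension at most $h^0(E^+,M(1))$. Frame the deformations at $T=S\cup\{v\mid\infty\}$, and put $R^{\rm loc}=\widehat\bigotimes_{v\in T}R_v$. By the Greenberg–Wiles formula, the framed deformation ring is generated over $R^{\rm loc}$ by
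$$q+\dim(\text{dual Selmer group})-h^0(E^+,M(1))\le q$$
elements. This cancellation is the one observed in [Tho17].

At a real place, a lift is a symmetric matrix, of fixed determinant if $p=2$. So $R_v$ is formally smooth of relative dimension $\dim M-N(N-1)/2$. It follows that $R_\infty=R^{\rm loc}[[x_1,\dots,x_q]]$ is equidimensional of dimension $1+|T|\dim M+q$.

*Automorphic forms.* Use the definite unitary group that is quasi-split at all finite places [Lab11]. Take the weight of $\pi$, and fix the central character if $p=2$. After enlarging $S$, take a sufficiently small level, hyperspecial outside $S$, at which $\pi$ occurs.

At $v\in Q_j$ take the parahoric subgroup with Levi blocks $(A,d)$ of sizes $(N-1,1)$. Map it to the maximal $p$-quotient $\Delta_v$ of $k(v)^\times$, by $d$ if $p$ is odd and by $d^{1-N}\det A$ if $p=2$. Use the kernel as level. Localize at $\bar r$ and at the eigenvalue $\alpha_v$ of the operator $\mathrm{diag}(1,\dots,1,\varpi_v)$.

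A constituent on which $\Delta_v$ acts non-trivially is a principal series of the allowed form. A constituent on which it acts trivially is unramified. The only other possibility is a Steinberg block of size two, and then $\alpha_v$ would be a repeated residual eigenvalue.

The localized modules are thus free over $\mathcal O[\prod\Delta_v]$ of constant rank. The deformation ring acts on their coinvariants through the Hecke algebra $\mathbb T$ of the original level.

Patching gives an $R_\infty$-module that is finite free over a power series ring of dimension $1+|T|\dim M+q$. Its support is therefore a union of components of $R_\infty$. It contains the point $r_\pi$, and hence the component given by the $C_v$. So $\mathrm{Spec}\,R\subset\mathrm{Spec}\,\mathbb T$. ∎

### 2.3. Some local deformation rings

We call two local $\ell$-adic representations *potentially connected* if, over some finite extension, they have trivial reduction and lie on a common component.

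**Lemma 2.3.1.** *For pure representations, this relation does not depend on the lattices. It holds for any two potentially unramified representations away from $\ell$. It also holds for any two Steinberg representations, provided they have weight $0$ when the place is above $\ell$.*

*Proof.* Two lattices are related by a diagonal matrix in suitable bases. Over a finite extension, the representation is trivial modulo a high power of $\ell$. Its conjugates by a polyannulus of diagonal matrices then form an irreducible family with trivial reduction. This proves the first assertion.

Unramified lifting rings are smooth. Away from $\ell$, two Steinberg representations differ by conjugation and an unramified twist.

Above $\ell$, after an unramified twist, they have the same $(\varphi,N)$-module. The admissible filtrations are those opposite to the monodromy flag at each embedding, and these form an affine space. Join the two filtrations by a line.

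This gives a filtered module over $L[x]$, for a coefficient field $L$, which is a successive extension of Tate objects. It is a union of finite-dimensional admissible submodules. Fontaine's functor therefore gives an upper triangular representation over $L[x]$ with constant diagonal. After a diagonal conjugation and a finite extension, it has trivial reduction on the closed unit disc. ∎

Let $m$ be an odd prime, and let $t,q$ be primes such that $q$ has order $m$ modulo $t$. For a character $\theta$ of $I_{\mathbb Q_q}$ of order $t$, put $\tau_\theta=\bigoplus_{i=0}^{m-1}\theta^{q^i}$.

**Lemma 2.3.2.** *Fix $m$ and $t$, and let $q$ be sufficiently large. Let $\bar\rho$ be a semisimple mod $q$ representation of $G_{\mathbb Q_q}$. Its potentially crystalline lifting ring of weight $0$ and type $\tau_\theta$ is zero or has geometrically irreducible generic fibre.*

*Proof.* We use the local models $M(\eta,\nabla_{\mathbf a})$ of [LLHLM23]. Their unibranch theorem has a polynomial genericity hypothesis. We avoid it by repeating their spreading out argument with $\mathbf a$ fixed.

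The base $q$ digits of the exponent of $\theta$ are $(qb_{i+1}-b_i)/t$, for distinct integers $0<b_i<t$. So $\tau_\theta$ lies arbitrarily deep in the lowest alcove as $q\to\infty$. The parameter $\mathbf a_{\tau_\theta}$ consists of the exponents divided by $1-q^m$, that is, of the numbers $-b_i/t$. It ranges over a finite subset of $\mathbb Q^m$ independent of $q$.

For a sufficiently deep type, [LLHLM23, Theorem 7.3.2] embeds the charts of the potentially crystalline stack into those of the local model. This part uses only Elkik's theorem, and the depth required depends only on $m$. Up to formal variables, our ring is thus a quotient, of the same dimension, of the completed local ring of $M(\eta,\nabla_{\mathbf a})$ at a torus-fixed point. It suffices to prove that this completed ring is a domain for every large $\mathcal O$.

Replace $-q$ by a variable $z$ in the definition of the model. Let $B$ be the coordinate ring, over $\mathbb Q[z]$, of the chart at the fixed point. We use two facts from [LLHLM23, §§3.3–3.4]. The ring $B[1/z]$ is smooth over $\mathbb Q[z^{\pm1}]$ with geometrically irreducible fibres. A contracting torus action grades $B$ non-negatively, with $B_0=\mathbb Q$ and $\deg z>0$.

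Choose $e$ so that the normalization $B'$ of $B[y]/(y^e-z)$ has reduced fibre at $y=0$. It is graded, with $B'_0=\mathbb Q$. Spread these properties out over $\mathbb Z[1/D]$.

For $q\nmid D$, specialize $y$ to $(-q)^{1/e}\in\mathcal O$. The resulting algebra is flat, with smooth generic fibre and reduced special fibre, so it is normal. It is finite over the chart of $M(\eta,\nabla_{\mathbf a})$ and has the same generic fibre. By the grading, it has exactly one point above the fixed point. Hence the completed local ring is a domain. ∎

## 3. Base change in prime rank

### 3.1. Statement of the main result

Fix an odd prime $m$, a CM field $K$, and a totally real field $F$ with Galois closure $\tilde F$ over $\mathbb Q$. We say that an RACSDC representation $\pi$ over a CM field $E$ *ascends* if $r_\pi|_{G_{EF}}$ is automorphic. This does not depend on $\ell$ or $\iota$.

**Theorem 3.1.1.** *Let $\tau$ be an RACSDC representation of $\mathrm{GL}_m(\mathbb A_K)$. If $\tau$ is supercuspidal at a place that splits completely in $K\tilde F$, then $\tau$ ascends.*

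### 3.2. Reduction to a single space of forms

We construct pairs $(\pi_1,\pi_2)$ of RACSDC representations with the following property:

$$\pi_2\text{ ascends, and if }\pi_1\text{ ascends then so does }\tau.\tag{$*$}$$

Each pair will come from the previous one by (L). The residual representations will be irreducible over the compositum with $\tilde F(\zeta_\ell)$, so (A) and (S) preserve $(*)$.

Start with $\pi_1=\tau$. Let $\pi_2$ be induced from a character of a cyclic CM extension of degree $m$ disjoint from $K\tilde F$.

**3.2.1. Weight zero.** Choose a large split prime $\ell_0$ by (I), and another prime $\ell'$. Take a solvable CM extension $E_0/K$, disjoint from the field cut out by the residual representations and $\tilde F(\zeta_{\ell_0})$. Arrange that the places above $\ell_0$, $\ell'$ and all ramified primes are split over $E_0^+$, and that $\bar r_{\pi_i}$ and $\bar\varepsilon$ are trivial there.

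By (L) we may assume that the $\pi_i$ are defined over $E_0$, have weight $0$, and are Steinberg above $\ell'$. Their Galois representations are then irreducible on every open subgroup.

**3.2.2. Steinberg level.** Let $A_0$ be the first layer of the cyclotomic $\mathbb Z_m$-extension of $E_0\tilde F$. Choose a large prime $\ell_1$, split in $E_0\tilde F$, such that both residual representations are irreducible over $A_0(\zeta_{\ell_1})$. Let $L$ be the Galois closure over $\mathbb Q$ of the field they cut out over $A_0(\zeta_{\ell_1})$. Let $d$ be the prime-to-$\ell_1$ part of $[L:\mathbb Q]$.

Let $\Sigma_0$ consist of the primes that are at most $2m^2$, divide $d$, or ramify in $E_0\tilde F$ or in a $\pi_i$. Choose a totally real solvable Galois field $F_1$, disjoint from $L$ and split at $\ell_1$, whose completions at $\Sigma_0$ contain those of $L$. Let $\Sigma$ be the union of $\Sigma_0$ and the primes ramified in $F_1$.

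Let $F_2$ be a large finite layer of the compositum of the $\mathbb Z_r$-extensions of $\mathbb Q$ for $r\mid d$. We require every prime of $\Sigma\setminus\Sigma_0$ to have residue degree divisible by $d$ in $F_2$. Put $E=E_0F_1F_2$.

Then $E\tilde F$ is unramified outside $\Sigma$, and $E^+\neq\mathbb Q$. The residual representations remain irreducible over $E\tilde F(\zeta_{\ell_1})$. Otherwise, since $F_2$ is cyclic and $m$ is prime, they would be reducible over $A_0F_1(\zeta_{\ell_1})$.

Every place $w$ above $\Sigma$ is split over $E^+$ and has $Nw\equiv1 \pmod{\ell_1}$. At $w$, the residual representations are unramified with unipotent Frobenius. Such a representation has a Steinberg lift. To see this, lift Frobenius to a triangular matrix with diagonal $1,Nw,\dots,Nw^{m-1}$, and take a small multiple of a compatible regular nilpotent operator.

We add one more prime to $\Sigma$. Choose split places $w_1,\dots,w_h$ outside $\Sigma$ that generate the class group of the norm one torus of $E/E^+$. Consider the elements $\gamma$ of degree $m$ over $E$ such that $\gamma\prod Nw_i$ is integral and all conjugates of $\gamma$ have absolute value $1$. There are finitely many. Add to $\Sigma$ a large prime that splits completely in $EL$ and in all the fields $E(\gamma)$.

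By (L) we may now assume that the $\pi_i$ are defined over $E$, have weight $0$, are Steinberg above $\Sigma$, and are unramified elsewhere.

**3.2.3. Two supercuspidal places.** Recall [LP11, Theorem 0.2]. There is a constant $J(n)$ such that any finite $H\subset\mathrm{GL}_n(\overline{\mathbb F}_\ell)$ has normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ with these properties:

- $[H:\Gamma_1]\le J(n)$;
- $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $\ell$;
- $\Gamma_2/\Gamma_3$ is abelian of order prime to $\ell$, and $\Gamma_3$ is an $\ell$-group.

Put $D_0=\max(J(m),m!)$. Let $E'$ be a Galois number field containing $E\tilde F$ and all extensions of $E$ of degree at most $D_0$ unramified outside $\Sigma$. Fix $w$ above $\Sigma$ and put $g_0=\mathrm{Frob}_w^{[E':E]}$.

By Kummer theory, a positive density of primes $t$ split in $E$ and have $m$ dividing the order of $\varepsilon(g_0)$ modulo $t$. By (I), choose a large such $t$ with both residual representations irreducible over $E\tilde F(\zeta_t)$.

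Some power $g$ of $g_0$ has $\bar\varepsilon(g)$ of order $m$. Since $\pi_{i,w}$ is Steinberg, the eigenvalues of $\bar r_{\pi_i}(g)$ form a coset of $\mu_m$. Chebotarev's theorem gives arbitrarily large primes $q$, split in $E'$ and of order $m$ modulo $t$, with a place $\mathfrak q\mid q$ whose Frobenius acts as $g$.

At $\mathfrak q$, both residual representations have lifts of type $\tau_\theta$, induced from the unramified extension of degree $m$. Apply (L) with these lifts, keeping all other local components.

Do this twice, obtaining $(t_j,q_j,\mathfrak q_j,\theta_j)$ for $j=1,2$. We take the four primes distinct and outside $\Sigma$. We take $t_j$ large in terms of $m$, $\Sigma$ and $F$, and $q_j$ large enough for Lemma 2.3.2.

Let $\mathcal A$ be the set of RACSDC representations over $E$ of weight $0$ that are:

- Steinberg above $\Sigma$;
- of type $\tau_\theta$ at $\mathfrak q_j$, for some $\theta$ of order $t_j$;
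- unramified away from $\Sigma$, $\mathfrak q_j$ and $\mathfrak q_j^c$.

Our final pair $(\pi_1,\pi_2)$ lies in $\mathcal A$, and its two members have the same types.

### 3.3. Congruences

**Proposition 3.3.1.** *Let $\pi,\pi'\in\mathcal A$ have the same residual representation $\bar r$ for some $\ell$ and $\iota$. If $\pi$ ascends, so does $\pi'$.*

*Proof.* For some $j$ we have $\ell\notin\{t_j,q_j\}$. Then $\bar r$ is irreducible on the decomposition group at $\mathfrak q_j$, and hence on $G_{EF}$.

*Case 1: $\ell\notin\Sigma$.* Here $\ell>2m^2$ is unramified in $EF$. At some place above $\ell$, the representation $r_\pi$ is Fontaine–Laffaille. There the ratio of two tame inertial characters of $\bar r$ has signed $\ell$-adic digits of absolute value less than $m$. So the ratio cannot be $\bar\varepsilon^{(\ell-1)/m}$. Since $m$ is prime, $\bar r$ remains irreducible over $EF(\zeta_\ell)$.

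If $\ell\ne q_1,q_2$, apply (A). If $\ell=q_j$, then $\pi$ and $\pi'$ have the same types. They are potentially connected at every place, by Lemmas 2.3.1 and 2.3.2 and the smoothness of Fontaine–Laffaille rings. Apply (M) and (S).

*Case 2: $\ell\in\Sigma$.* We show that the image $H$ of $\bar r$ is good, following [KLS08, §2]. A normal subgroup of index at most $D_0$ cuts out a field unramified outside $\Sigma$, because $t_j>D_0$. This field lies in $E'$. So the subgroup contains the image $\mathcal D$ of the decomposition group at $\mathfrak q_1$.

Irreducibility gives $\Gamma_3=1$. If $\Gamma_2$ were not scalar, $H$ would have an abelian normal subgroup of index at most $m!$. That subgroup would contain the irreducible group $\mathcal D$, which is impossible.

Thus $\Gamma_1$ is generated by scalars and a central product $\mathcal S$ of quasi-simple groups. It is irreducible of prime degree, so there is only one factor. By [Ste68], the representation of $\mathcal S$ extends to a simple algebraic group $\mathbf G$.

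Inertia at $\mathfrak q_1$ gives an element of $\mathcal S$ of order $t_1$ with distinct eigenvalues, and Frobenius permutes its eigenlines cyclically. So the Weyl group of $\mathbf G$ has an element of order $m$. Hence $\mathbf G$ has rank at least $m-1$, and its image is $\mathrm{SL}_m$. As $t_1$ is large, $\bar r(G_{EF})$ contains $\mathcal S$ and is good by Lemma 2.1.2.

If $\ell=2$, twist $\pi'$ by a character of $2$-power order so that the determinants agree. Now apply Lemma 2.3.1, Theorem 2.2.1 and (S). ∎

### 3.4. Connectedness of the Hecke algebra

Let $D$ be a central division algebra of degree $m$ over $E$, ramified exactly above $\Sigma$, with an involution of the second kind. Since $m$ is odd, we can arrange that its unitary group $G$ is compact at infinity and quasi-split at the finite places outside $\Sigma$. Let $U\subset G(\mathbb A_{E^+}^\infty)$ be maximal compact, and hyperspecial outside $\Sigma$.

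Let $\sigma(\theta)$ be the cuspidal representation of $\mathrm{GL}_m(\mathbb F_q)$ attached to $\theta$. Choose a $\mathbb Z$-lattice $\Lambda$ with an action of $U$, whose complexification is a sum of copies of all the Galois conjugates of $\sigma(\theta_1)\otimes\sigma(\theta_2)$. Give $\Lambda$ an invariant positive definite form, and put
$$\mathcal M=\{f:G(E^+)\backslash G(\mathbb A_{E^+}^\infty)\to\Lambda\ :\ f(gu)=u^{-1}f(g)\}.$$

Let $\mathbb T\subset\mathrm{End}(\mathcal M)$ be the ring generated by the unramified Hecke operators at split places. Unramified characters of $D_w^\times$ correspond to Steinberg representations. So base change and descent for $G$ identify the complex points of $\mathbb T$ with $\mathcal A$ ([CL99], [HL04]; see [CHT08, §3.3]).

The set of ascending representations is stable under $\mathrm{Aut}(\mathbb C)$ by [Clo90]. By Proposition 3.3.1, it is cut out by an idempotent $e\in\mathbb T$. This idempotent is self-adjoint on $\mathcal M$.

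By the last choice in 3.2.2, none of the fields $E(\gamma)$ embeds in $D$. So any $\gamma\in G(E^+)$ with $\gamma\prod Nw_i$ integral is central. This has two consequences.

1. The stabilizers of points of $X=G(E^+)\backslash G(\mathbb A^\infty_{E^+})/U$ are central. They act trivially on $\Lambda$, because $t_j\nmid q_j-1$. Hence $\mathcal M$ is an orthogonal sum of copies of $\Lambda$ indexed by $X$.
2. Write $U\,\mathrm{diag}(\varpi_{w_i},1,\dots,1)\,U=\bigsqcup g_aU$. For every $g$, the points $gg_a$ are distinct in $X$.

A positive definite lattice has a unique orthogonal decomposition into indecomposable sublattices, by the theorem of Eichler and Kneser [Kne54]. So $e$ preserves each copy of $\Lambda$. That is, $(ef)(g)=e(g)f(g)$ for a function $e(g)\in\mathrm{End}(\Lambda)$.

Since $e$ commutes with the Hecke operator in (2), we get $e(gg_a)=e(g)$. Thus the function $e$ is right invariant under $\mathrm{GL}_m(E_{w_i})$ for all $i$. By strong approximation, it is right invariant under the finite adelic points of the derived group.

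So $e(g)$ commutes with $\mathrm{SL}_m(\mathbb F_{q_1})\times\mathrm{SL}_m(\mathbb F_{q_2})$. By the choice of the $w_i$, all values of $e$ are conjugate under $U$.

The representation $\sigma(\theta_1)\otimes\sigma(\theta_2)$ has no self-twist, so it is irreducible on that subgroup. By Schur's lemma, $e$ acts by a single scalar on all forms of this type. The scalar is $1$ because $\pi_2$ ascends. Hence $\pi_1$ ascends, and Theorem 3.1.1 follows from $(*)$. ∎

## 4. A converse theorem

### 4.1. Setup and statement

**4.1.1.** In this section $K$ is a CM field, $F=K^+$ and $d=[K:\mathbb Q]$. Let
$$V=X\oplus Ke_0\oplus X^*$$
be the hermitian space in which $X=K^n$ and $X^*$ are dual isotropic subspaces, orthogonal to the unit vector $e_0$.

Let $G$ be $\mathrm U(V)$ modulo its centre. Since $\dim V$ is odd, points of $G$ lift to $\mathrm U(V)$. Let $H=\mathrm U(X\oplus X^*)\subset G$.

The stabilizer of $X$ is $P=\mathrm{GL}_n\ltimes R$, where $\mathrm{GL}_n$ is taken over $K$ and $R$ is the unipotent radical. The map $x(u)=ue_0-e_0$ identifies $R/(R\cap H)$ with $X$. Let $U_n\subset\mathrm{GL}_n$ be the upper unipotent group, and put $U=U_nR$. Let $\psi$ be the standard character of $\mathbb A_K/K$. Extend it to $U$ using the superdiagonal entries of $U_n$ and the last coordinate of $x(u)$.

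Let $S$ be a finite set of places of $\mathbb Q$. We assume that it contains $\infty$, $2$ and the primes ramified in $K$, and that $O_K[1/S]$ is principal. Write $\mathbb A=\mathbb A_K^S$, and let $\hat O$ be its ring of integers. A subscript $S$ denotes points at the places above $S$, and a superscript $S$ denotes adelic points outside $S$. We write $G(\hat O)$ and $H(\hat O)$ for the standard maximal compact subgroups outside $S$.

Let $\alpha=(\alpha_v)$ be a family of conjugacy classes of unitary $n\times n$ matrices, indexed by the places of $K$ outside $S$.

**Theorem 4.1.2.** *There is a constant $M_0=M_0(K,n,S,\alpha)$ with the following property. Let $\pi_S$ be an irreducible generic unitary representation of $G_S$. Assume it is supercuspidal at the finite places, and that its $K_\infty$-finite matrix coefficients are $O(\|g\|^{-M_0})$.*

*Suppose there is a function $\gamma_S(s)$ such that, for every generic cuspidal $\pi$ on $G$ with $S$-component $\pi_S$:*

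- *$\pi$ is tempered outside $S$;*
- *$L^S(s,\pi\times\alpha)$ is entire, with polynomial growth in vertical strips;*
- *$L^S(s,\pi\times\alpha)=\gamma_S(s)\,\epsilon^S(s,\pi\times\alpha)\,L^S(1-s,\pi^\vee\times\alpha^{-1})$.*

*Then the $\alpha_v$ are the Satake parameters of an isobaric automorphic representation of $\mathrm{GL}_n(\mathbb A_K)$.*

The factors $L^S$ and $\epsilon^S$ include the places outside $S$ where $\pi$ ramifies.

The idea is as follows. The Whittaker series of $\alpha$ defines a distribution on $\mathbb A^n$. Testing the functional equations against Poincaré series, we show that this distribution is concentrated at rational points. Its mass at the origin is invariant under $\mathrm{GL}_n(K)$, and it gives the automorphic form.

**4.1.3. Zeta integrals.** Let $\Pi$ be the unramified representation of $\mathrm{GL}_n(\mathbb A)$ with parameters $\alpha$, in its $\bar\psi$-Whittaker model. Let $W_\alpha$ be its normalized spherical vector. Let $\varphi$ be a cusp form, fixed by $H(\hat O)$, in the $\pi_S$-isotypic space. Put
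$$Z(s,\varphi)=\int_{U_n(\mathbb A)\backslash \mathrm{GL}_n(\mathbb A)}W_\varphi(a)W_\alpha(a)|\det a|^{s-\frac{n+1}2}\,da,\qquad \Lambda(s,\varphi)=D(s)Z(s,\varphi).$$
Here $D(s)=L^S(2s,\alpha,\mathrm{As})$ is the Asai factor occurring in the unramified computation of [BAS09]. Define $\Lambda^*$ in the same way from $\alpha^*=(\alpha^c)^{-1}$.

By the Iwasawa decomposition, the local factors of $Z$ are the Rankin–Selberg integrals for $\mathrm U_{2n+1}\times\mathrm{GL}_n$ with a spherical section. Their gamma factors are those of the local parameters [CW23, Theorems 1.1 and 1.2]. The Gindikin–Karpelevich formula then gives
$$D_v^*(1-s)Z_v^*(1-s)=\gamma(s,\pi_v\times\alpha_v)\,D_v(s)Z_v(s).$$

By temperedness, $D_vZ_v/L_v$ is holomorphic for $\mathrm{Re}\,s>0$. By this identity it is entire. So $\Lambda(s,\varphi)$ is entire, has polynomial growth in vertical strips, and satisfies
$$\Lambda(s,\varphi)=\gamma_S(s)\Lambda^*(1-s,\varphi).\tag{1}$$

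### 4.2. Poincaré series

Below, $A$ denotes an exponent that depends only on $K,n,S,\alpha$ and may change from line to line. We will choose $\sigma$ large in terms of these exponents, and then $M_0$ large in terms of $\sigma$. Implied constants may depend on $\pi_S$, $\sigma$ and an element $h\in P_S$. For fixed finite part of $h$, they are polynomially bounded in $\|h_\infty\|$.

**4.2.1. The distribution.** Since $\pi_S$ is generic and square-integrable, there are $K_\infty$-finite vectors $v_0,v_1$ such that
$$\mathcal W(g)=\int_{U_S}\langle \pi_S(u)v_0,\pi_S(g)v_1\rangle\bar\psi(u)\,du$$
has $\mathcal W(1)\ne0$; compare [KLS08, §4]. At the finite places, $\mathcal W$ has compact support modulo $U$. At infinity, $\mathcal W(utk)\ll\|t\|^{-M_0/3}$ in Iwasawa coordinates.

For $h\in P_S$ put
$$\kappa(h)=\mathcal W(h)\,|\det h|^{-\frac{n+1}2}\int_{(2)}D(s)e^{s^2}\Big(\frac{y_0}{|\det h|}\Big)^s ds,$$
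where $y_0>0$ is chosen so that $\kappa(1)\ne0$. For $W\in\Pi$ and a compact open $B\subset\mathbb A^n$, define
$$\mu_h(W,B)=\sum_{\delta\in U_n(K)\backslash\mathrm{GL}_n(K)}\kappa(\delta h)\,W(\delta)\int_B\bar\psi(\xi_\delta x)\,dx,$$
where $\xi_\delta$ is the last row of $\delta$. Write $\mu_h(B)=\mu_h(W_\alpha,B)$.

Absolute and locally uniform convergence will follow from (3) and Lemma 4.2.3. For $\gamma\in\mathrm{GL}_n(K)$ and $u\in R(F)$, a change of variables gives
$$\mu_{\gamma h}(\gamma W,\gamma B)=|\det\gamma|_{\mathbb A}\,\mu_h(W,B),\qquad \mu_{uh}(W,B+x(u))=\mu_h(W,B).\tag{2}$$

**4.2.2. Unfolding.** For an integer $N$ prime to $S$, let $\mathcal K(N)\subset G(\hat O)$ be the principal congruence subgroup. Take $g\in\mathrm{GL}_n(\mathbb A)$ such that conjugation by $g^{\pm1}$ sends $\mathcal K(N^{i+1})$ into $\mathcal K(N^i)$ for $i=0,1$. Take $x\in\hat O^n$ and an integral $u_0\in R^S$ with $x(u_0)=x$. Put
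$$B=x+N\hat O^n,\qquad Y=|\det g|^{-1}.$$

Let $f$ be the characteristic function of $\mathcal K(N)u_0gH(\hat O)$. It is supported in $u_0gG(\hat O)$ and is right invariant under $\mathcal K(N^2)$. The Poincaré series
$$\varphi(g')=\sum_{\gamma\in G(F)}\langle\pi_S(\gamma g'_S)v_0,\pi_S(h)v_1\rangle\, f(\gamma g'^S)$$
is a cusp form to which 4.1.3 applies. Unfolding gives
$$Z(s,\varphi)=\sum_{\gamma\in G(F)/U(F)}\mathcal W(\gamma^{-1}h)I_\gamma(s),$$
$$I_\gamma(s)=\int_{\mathrm{GL}_n(\mathbb A)}\int_{R^S}f(\gamma ua)\bar\psi(u)W_\alpha(a)|\det a|^{s-\frac{n+1}2}\,du\,da.$$

We first compute the terms with $\gamma X=X$. The support of $f$ meets $P^S$ in a set $\mathcal N\cdot g\,\mathrm{GL}_n(\hat O)$ with $\mathcal N\subset R^S$. The set $\mathcal N$ is stable under $R^S\cap\mathcal K(N)$. Applying its elements to $e_0$ shows that $x(\mathcal N)=B$. So Haar measure on $\mathcal N$ pushes forward to $c_f\,dx$ on $B$, with $c_f\ge N^{-A}$.

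Conjugation by $\delta$ scales $du$ by $|\det\delta|_{\mathbb A}^{n+1}$. Hence
$$I_{\delta^{-1}}(s)=c_f\,Y^{\frac{n+1}2-s}\,|\det\delta|_S^{-s-\frac{n+1}2}\,W_\alpha(\delta g)\int_B\bar\psi(\xi_\delta x')\,dx'.\tag{3}$$

We sort the other terms by the maximal isotropic subspace $X'=\gamma X$. Call $X'$ *incident* if every integral vector of $X'$ is orthogonal to $e_0+x$ modulo $N$. The vector $\gamma uae_0$ is orthogonal to $\gamma X$. So $I_\gamma=0$ unless $\gamma X$ is incident.

The height $\mathrm{ht}$ of a subspace is the product, over the places of $K$, of the normalized norms of a Plücker vector. Let $\mathrm{ht}_g$ be the height obtained by replacing the standard lattice outside $S$ by its image under $u_0g$. Then $\mathrm{ht}_g(X)=Y$.

**Lemma 4.2.3.** *There is $\sigma_0$, depending only on $K,n,S,\alpha$, such that for $\mathrm{Re}\,s=\sigma\ge\sigma_0$ and $T>0$,*
$$\sum_{\mathrm{ht}_g(\gamma X)\ge T}|\mathcal W(\gamma^{-1}h)I_\gamma(s)|\ll N^AT^{\sigma_0-\sigma}.$$
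*The same holds with $\alpha^*$ in place of $\alpha$.*

*Proof.* Write $\gamma^{-1}u_0g\in U^S\,t\,G(\hat O)$ with $t=\mathrm{diag}(t_1,\dots,t_n)$, and put $\nu=|\det t|^{-1}$. Let $\tau\ge1$ be the norm of the archimedean torus part of $\gamma^{-1}h$.

Suppose $I_\gamma\ne0$. The support of $W_\alpha$ forces $t_i/t_{i+1}\in\hat O$. Invariance of $f$ under $\mathcal K(N^2)$ forces $N^2t_n\in\hat O$. Therefore $\nu\ge N^{-A}$ and $\|t\|\le(N\max(1,\nu))^A$.

The integrand is supported in one coset of $P(\hat O)$, of volume $\nu^{-n-1}$. So the term is
$$\ll (N\max(1,\nu))^A\,\nu^{-\sigma}\tau^{-M_0/3}.$$
We also have $\mathrm{ht}_g(\gamma X)\ll\nu\tau^A$.

Modulo $U(F)$, we may assume that the unipotent part of $\gamma^{-1}$ in these decompositions lies in a fixed compact set. Then $\gamma$ has height $\ll(N\max(1,\nu)\tau)^A$. The number of $\gamma$ with $\nu$ and $\tau$ in given dyadic ranges satisfies a bound of the same form.

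For $M_0$ large in terms of $\sigma$, we have
$$\nu^{-\sigma}\tau^{-M_0/3}\ll T^{\sigma_0-\sigma}(\nu\tau)^{-\sigma_0}.$$
Now sum over dyadic $\nu\ge N^{-A}$ and $\tau\ge1$. ∎

**Lemma 4.2.4.** *Suppose $Y\ge1$, and that every incident $X'\ne X$ has $\mathrm{ht}_g(X')\ge Y^2$. Then*
$$\mu_h(gW_\alpha,B)\ll N^AY^{-\sigma}.$$

*Proof.* Integrate $\Lambda(s,\varphi)e^{s^2}(y_0Y/|\det h|)^s$ over the line $\mathrm{Re}\,s=\sigma$. By (3), the terms with $\gamma X=X$ contribute
$$c_f\,(Y|\det h|)^{\frac{n+1}2}\,\mu_h(gW_\alpha,B).$$
By Lemma 4.2.3, the other terms contribute $O(N^AY^{\sigma}Y^{2(\sigma_0-\sigma)})$.

On the other hand, move the contour to $\mathrm{Re}\,s=-\sigma$ and use (1). Every subspace contributing to $\Lambda^*(1-s,\varphi)$ has $\mathrm{ht}_g\ge1$. So Lemma 4.2.3 bounds the whole integral by $O(N^AY^{-\sigma})$. Finally, $Y\le N^A$. ∎

### 4.3. Concentration near rational points

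Put $\eta=1/20$ and $r_0=dn$. The *size* of a vector over $O_K$ is the largest absolute value of a conjugate of one of its entries.

We call a class $x+N\hat O^n\subset\mathbb A^n$ *major* if $bx-a\in N\hat O^n$ for some integer $0<b\le N^\eta$ and some $a\in O_K^n$ of size at most $N^\eta$. Otherwise we call it *minor*.

**Proposition 4.3.1.** *For minor classes with $x$ in a fixed compact set,*
$$\mu_h(x+N\hat O^n)\ll N^{-2r_0-2}.$$

*Proof.* By (2), we may translate by one of finitely many rational vectors. After halving $\eta$, we may therefore assume $x\in\hat O^n$. We may also assume that $N$ is large.

Fix a prime $p\notin S$, and let $c$ be a large multiple of $n!$. A *relation* is a pair $(b,a)\in O_K^n\times O_K$ with $b\cdot x+a\equiv0\pmod N$. Let $\mathcal Y$ be the space of linear forms on $X$ spanned by the $b$ from relations of size at most $p^{A_1c}$. The constant $A_1$ is chosen below.

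If $\dim\mathcal Y=n$, Cramer's rule gives a congruence as in the definition of a major class, of size at most $p^{A_2c}$. Take $c$ maximal with $p^{A_2c}\le N^\eta$. Then the annihilator $X_0\subset X$ of $\mathcal Y$ has dimension $j\ge1$.

Short relations may give incident subspaces of small height. We use the Hecke action at $p$ to pass to lattices for which these subspaces have large height.

Choose $k\in\mathrm{GL}_n(O_K\otimes\mathbb Z_p)$ carrying the span of the first $j$ basis vectors to $X_0\otimes\mathbb Q_p$. Let $t=\mathrm{diag}(p1_j,1_{n-j})$ and $J=c(n+1)/j$. The Iwahori–Hecke operator $\mathcal U$ of $t$ is invertible on the finite-dimensional space of Iwahori-fixed vectors of $\Pi_p$. That space lies in the span of finitely many translates $\omega W_\alpha$.

Expanding $W_\alpha=k\,\mathcal U^J(\mathcal U^{-J}W_\alpha)$ and using the central character, we get
$$W_\alpha=\sum_i\lambda_i\,g_iW_\alpha,\qquad \sum|\lambda_i|\le p^{Ac},\qquad g_i=p^{-c}k\,u_i\,t^J\omega_i.\tag{4}$$
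Here the $u_i$ are integral and lie in the unipotent radical of type $(j,n-j)$, and the $\omega_i$ range over a fixed finite set.

Fix $g=g_i$, so that $Y\asymp p^{dc}$. Subdivide our class into classes modulo $Np^{Ac}$, so that 4.2.2 applies to each. We check the hypothesis of Lemma 4.2.4.

Suppose $X'\neq X$ is incident and $\mathrm{ht}_g(X')<Y^2$. Then $\mathrm{ht}(X')\le p^{Ac}$. By Minkowski's theorem, $X'$ is spanned by vectors over $O_K$ of size at most $p^{A_1c}$. This is how $A_1$ is chosen; it does not depend on $X_0$.

Each of these vectors gives a relation. So the space $\mathcal Y'$ of linear forms on $X$ defined by pairing with $X'$ is a non-zero subspace of $\mathcal Y$. Its annihilator is $X'\cap X$, which equals $X'\cap X^\perp$.

The filtration $X\subset X^\perp\subset V$ and the duality of heights give
$$\mathrm{ht}_g(X')\gg\mathrm{ht}_g(X'\cap X)\,\mathrm{ht}_g(\mathcal Y')\asymp Y\,\mathrm{ht}_g(\mathcal Y')^2.$$
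Up to bounded index, the image of $g\hat O^n$ in $X/X_0$ is $p^{-c}$ times the standard lattice. So $\mathrm{ht}_g(\mathcal Y')\gg p^{dc}\,\mathrm{ht}(\mathcal Y')\gg Y$. Thus $\mathrm{ht}_g(X')\gg Y^3$, a contradiction for large $c$.

Lemma 4.2.4 and (4) now give $\mu_h(x+N\hat O^n)\ll N^Ap^{-dc\sigma}$. Since $p^c\gg N^{\eta/A_2}$, it suffices to take $\sigma$ large. ∎

### 4.4. Proof of Theorem 4.1.2

Write $\hat O=O_p\times\hat O'$, where $O_p=O_K\otimes\mathbb Z_p$. For $r\in K^n\cap O_p^n$ put
$$B(r,j)=(r+p^jO_p^n)\times\hat O'^n.$$
We say that $r$ has height at most $T$ if $r=a/b$ with $0<b\le T$ an integer and $a$ of size at most $T$. Two points of heights at most $T$ and $T'$ that are congruent modulo $p^j>2TT'$ are equal.

**4.4.1. Point masses.** Let $j$ be large, and let $r$ have height at most $p^{3\eta j}$. We claim that every class modulo $p^{3j}$ in $B(r,j)\setminus B(r,j+1)$ is minor. Indeed, a congruence $bx\equiv a$ of the allowed size forces $a/b=r$, and then $x\equiv r\pmod{p^{j+1}}$.

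By Proposition 4.3.1, the limit $c_h(r)=\lim_j\mu_h(B(r,j))$ exists. For $r$ as above, the error at stage $j$ is $O(p^{-3j(r_0+2)})$, uniformly in $r$.

The sets $B(r,j)$, for $r$ of height at most $p^{2\eta j}$, are disjoint. They cover all major classes modulo $p^{2j}$ in $\hat O^n$, and there are $O(p^{2\eta j(r_0+1)})$ of them. Therefore
$$\mu_h(\hat O^n)=\lim_{j\to\infty}\ \sum_{\text{height}(r)\le p^{2\eta j}}c_h(r).\tag{5}$$

**4.4.2. Independence of the neighbourhoods.** Put $c(h)=c_h(0)$. Let $B_j=C_j\times C'$, where $C'$ is a fixed compact open set away from $p$, and $C_j$ is a lattice between $p^{j+k}O_p^n$ and $p^{j-k}O_p^n$ for a fixed $k$. We claim that $\mu_h(B_j)$ tends to $c(h)$ if $0\in C'$, and to $0$ otherwise.

Compare $B_j$ with $B(0,j)$ in the first case, and with the empty set in the second. After increasing $k$, the difference is a disjoint union of boundedly many sets, each a union of classes modulo $N_0p^{j+k}$ for a fixed $N_0$. On each set we have $x_p\in p^{j-k}O_p^n$. We also have either $x_p\notin p^{j+k}O_p^n$, or $x_\ell\notin\ell^kO_\ell^n$ for one fixed prime $\ell\neq p$.

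Cut such a set into classes modulo $N=N_0p^{3j}\ell^i$, where $\ell^i\asymp p^j$ in the second alternative and $i=0$ in the first. In a major class, the condition at $p$ forces $a=0$. Then $bx\in N\hat O^n$, which contradicts the remaining condition. So all these classes are minor, and the claim follows.

**4.4.3. A Hecke eigenfunction.** The number $\mu_h(\hat O^n)$ is the value at $h$ of a Whittaker series on the mirabolic group $\mathrm{GL}_n\ltimes X$. The Whittaker coefficient of this series at the identity is $\kappa(1)\ne0$, by the usual computation [CPS94, §6]. So $\mu_h(\hat O^n)\ne0$ for some $h$. By (5), (2) and 4.4.2, there is $h_0\in P_S$ with $c(h_0)\ne0$.

The function $h\mapsto c(hh_0)$ on $\mathrm{GL}_n(K_S)$ is left invariant under $\mathrm{GL}_n(O_K[1/S])$. It is continuous and of moderate growth, by the uniformity of our estimates. So it defines a non-zero function $\Phi$ on $\mathrm{GL}_n(K)\backslash\mathrm{GL}_n(\mathbb A_K)/\mathrm{GL}_n(\hat O)$, invariant under a compact open subgroup.

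Represent a spherical Hecke operator outside $S$ by cosets $\gamma_i\mathrm{GL}_n(\hat O)$ with $\gamma_i\in\mathrm{GL}_n(K)$. Then $\sum\gamma_iW_\alpha=\lambda W_\alpha$ for a scalar $\lambda$. By (2) and 4.4.2,
$$\lambda\,c(h)=\sum_i|\det\gamma_i|_{\mathbb A}\,c(\gamma_i^{-1}h).$$
Thus $\Phi\cdot|\det|$ is a Hecke eigenfunction with parameters $\alpha$.

**4.4.4. Conclusion.** After convolution at infinity, we may assume that this function is smooth and of uniform moderate growth. One of its constant terms pairs non-trivially with a unitary cuspidal representation $\sigma'$ of a Levi subgroup $L$ [MW95, I.3.7]. The pairing is a non-zero continuous function $\phi$ on the real split centre $A_L\cong\mathbb R^r$.

The spherical Hecke algebra of $L$ at $v$ acts on such functions by translations, weighted by the eigenvalues of $\sigma'$. It is finite over the Hecke algebra of $\mathrm{GL}_n$. So $\phi$ is finite under translation by $\log Nv$ times a fixed lattice.

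Use two places of different residue characteristics. Then $\phi$ is finite under a dense subgroup of $A_L$, and by continuity under all of $A_L$. Its translates therefore span a space containing a character $\chi$ of $A_L$. Hence $\alpha$ is the family of Satake parameters of the representation induced from $\sigma'\otimes\chi$. ∎

## 5. Non-solvable descent

### 5.1. Automorphic induction

**Proposition 5.1.1.** *Let $K'/K$ be an extension of CM fields. Let $\sigma$ be a finite order twist of an RACSDC representation of $\mathrm{GL}_r(\mathbb A_{K'})$. For some $k\ge0$, the parameters $\mathrm{Ind}_{K'}^K\sigma\oplus1^{\oplus k}$ agree almost everywhere with those of an isobaric automorphic representation over $K$.*

*Proof.* Choose $k$ so that $m=2n+1$ is prime, where $n=r[K':K]+k$. Let $\alpha$ be the family in the statement. Let $S$ be as in 4.1.1. We require it to contain the primes ramified in $K'$ or in $\sigma$, and a prime that splits completely in the Galois closure of $K'$.

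Generic supercuspidal representations of $G$ exist at every finite place. At a split place this is clear. At a non-split place, take a sum of $m$ distinct conjugate-orthogonal characters with trivial product, and the generic member of its packet [Mok15, Moe07, Ato17]. At infinity, take generic discrete series with very regular infinitesimal character. Their matrix coefficients decay as fast as required [Mil77]. This defines $\pi_S$.

Let $\pi$ be generic and cuspidal with this $S$-component. It has a base change $\tau$ to $\mathrm{GL}_m(\mathbb A_K)$, compatible with local base change [KK04, Mok15]. Since $\tau$ is supercuspidal at the split places in $S$, it is RACSDC. In particular $\pi$ is tempered.

By Theorem 3.1.1, $\tau$ has an RACSDC base change $\tau'$ to $K'$. Comparing Galois representations shows that $\tau'$ is the local base change at every place. Hence
$$L^S(s,\pi\times\alpha)=L^S(s,\tau'\times\sigma)\,L^S(s,\tau)^k,$$
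and the same holds for $\epsilon^S$.

These functions are entire because $m>r$, and they have polynomial growth in vertical strips. The gamma factors above $S$ in their functional equations depend only on $\pi_S$ and $\sigma$. Theorem 4.1.2 now applies. ∎

### 5.2. Proof of Theorem 1.0.4

By Brauer's theorem, write $1=\sum n_i\,\mathrm{Ind}_{K_i}^K\chi_i$. Here each $K'/K_i$ is solvable and $\chi_i$ is a character of its Galois group. By (S), $r|_{G_{K_i}}$ comes from an RACSDC representation $\pi_i$. Normalize the Frobenius eigenvalues of $r$ to have absolute value $1$.

By Proposition 5.1.1, the Frobenius classes of $r$ agree almost everywhere with those of a virtual sum
$$\sum_j m_j\,\Pi_j|\cdot|^{s_j}.$$
The $\Pi_j$ are unitary and cuspidal, the $s_j$ are real, the pairs $(\Pi_j,s_j)$ are distinct, and the integers $m_j$ are non-zero.

The Euler product $L^S(s,r\times\Pi_j^\vee)$ converges absolutely for $\mathrm{Re}\,s>1$, by the Cauchy–Schwarz inequality. If $s_j$ is minimal, then by Rankin–Selberg theory it has order $-m_j$ at $s=1-s_j$. So all $s_j\ge0$. The same argument for $r^\vee$ shows that all $s_j=0$.

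Now compute the order of the pole of $L^S(s,r\times r^\vee)$ at $s=1$ in two ways. Since $r|_{G_{K'}}$ is irreducible, $\pi_i\otimes\chi_i\cong\pi_i$ only when $\chi_i=1$. Thus
$$\sum_j m_j^2=\sum_{\chi_i=1}n_i=1.$$
So $r$ agrees almost everywhere with a single cuspidal representation $\Pi$. It is conjugate self-dual by strong multiplicity one.

It remains to identify $\Pi_\infty$. For $v\mid\infty$, let $\phi_v$ be the common parameter of the $\pi_i$ at the places above $v$. It is determined by the Hodge–Tate weights of $r$.

Let $\chi$ be a unitary Hecke character of $K$. Compare the two functional equations of $L^S(s,r\otimes\chi)$. They show that
$$\prod_{v\mid\infty}\frac{\gamma(s,\Pi_v\otimes\chi_v)}{\gamma(s,\phi_v\otimes\chi_v)}$$
is a finite product of rational functions of $\ell^{-s}$, for various primes $\ell$.

The divisor of such a product is either empty or infinite within some vertical strip. A quotient of gamma functions has only finitely many zeros and poles in a strip, so the divisor is empty. By the Jacquet–Shalika bounds, $\prod_v L(s,\Pi_v\otimes\chi_v)$ and $\prod_vL(s,\phi_v\otimes\chi_v)$ then have the same poles.

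Take $\chi_v=(z/\bar z)^{\pm k}$ with $k$ large, and take much larger exponents at the other infinite places. If $\Pi_v$ has parameter $\bigoplus z^{a_j}\bar z^{b_j}$, we find that the multisets $\{a_j\}$ and $\{b_j\}$ are those of $\phi_v$. So $a_j+b_j\in\mathbb Z$. Unitarity and genericity force $a_j+b_j=0$. Hence $\Pi$ is RACSDC, and $r\cong r_\Pi$. ∎

## 6. The main theorem

We now prove Theorem 1.0.2. Fix $k$, $n$, $\mathfrak n$ and an odd prime $p$. It suffices to show that all the representations $\bar\rho$ in question are trivial on a single open subgroup of $G_k$. We may therefore enlarge $k$ whenever convenient.

### 6.1. Reduction to simple groups

Let $v\mid\mathfrak n$ be prime to $p$. By the theorem of Larsen and Pink, every $\bar\rho|_{G_{k_v}}$ becomes triangular over one fixed finite extension. The diagonal characters have bounded conductor, and unipotent inertia is cyclic of order dividing $p^n$. So a fixed further extension makes every $\bar\rho$ unramified at $v$. We may thus assume $\mathfrak n=1$.

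Now apply the same theorem to the global images, together with Hermite's theorem. We may assume that $k/\mathbb Q$ is Galois, and that each image is an extension of a product of simple groups of Lie type by an abelian group of order prime to $p$. The simple groups have characteristic $p$ and bounded rank.

Suppose the simple factors cut out only finitely many fields. Over their compositum, each $\bar\rho$ is a sum of tamely ramified characters that are unramified outside $p$. Class field theory then finishes the proof.

So assume, for a contradiction, that there are extensions $L/k$, unramified outside $p$, whose groups $\mathcal S_L=\mathrm{Gal}(L/k)$ are simple of Lie type and of unbounded order. We may assume that they all come from one adjoint simple group $\mathbf S$ over $\overline{\mathbb F}_p$.

### 6.2. A symplectic representation

Let $V_0$ be the composition factor of the Lie algebra of $\mathbf S$ whose highest weight is the highest root. It is an orthogonal representation of $\mathrm{Aut}(\mathbf S)$. We view it as a representation of $G_k$ through $\mathcal S_L$.

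Let $G'\subset G_{\mathbb Q}$ be the stabilizer of its isomorphism class. The quotient of $\mathrm{Aut}(\mathcal S_L)$ by the subgroup of algebraic automorphisms is cyclic, generated by the basic Frobenius or exceptional isogeny [Ste68]. This quotient permutes the twists of $V_0$ freely. So $G'$ acts on $\mathcal S_L$ through $\mathrm{Aut}(\mathbf S)$, and $V_0$ extends to an orthogonal representation of $G'$.

Let $V$ be its tensor induction to $G_{\mathbb Q}$. We may assume that $b=[G_{\mathbb Q}:G']$ is constant. The image of $G_{\mathbb Q}$ normalizes $\mathbf S^b$, which acts irreducibly on $V=V_0^{\boxtimes b}$.

The image of $G_k$ is a product of copies of $\mathcal S_L$. Each copy is embedded in a power $\mathbf S^e$ through a cyclic group of $e\le b$ twists. So it is the derived group of the fixed points of a Frobenius map permuting these $e$ factors cyclically. The parameter of this map tends to infinity with $|\mathcal S_L|$.

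By [KLS08] with $n=2$, there is a representation $\eta:G_{\mathbb Q}\to\mathrm{GL}_2(\overline{\mathbb F}_p)$ of determinant $\bar\varepsilon^{-1}$, with projective image $\mathrm{PSL}_2$ or $\mathrm{PGL}_2$ of an arbitrarily large finite field. Fix one that is large enough for Lemma 2.1.2. Put
$$N=2\dim V,\qquad \bar r_L=V\otimes\eta\otimes\bar\varepsilon^{\,1-N/2}.$$
This representation is symplectic with multiplier $\bar\varepsilon^{1-N}$. For $|\mathcal S_L|$ large, its image is good by Lemma 2.1.2 applied to $\mathbf S^b\times\mathrm{SL}_2$.

Choose a solvable CM field $K$, independent of $L$, such that:

- $\zeta_p\notin K$, and $K/K^+$ is unramified at all finite places and split above $p$;
- every $\bar r_L|_{G_K}$ is unramified outside $p$;
- every $\bar r_L|_{G_K}$ is triangular at the places above $p$.

This is possible because the last two conditions hold over fixed local extensions.

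### 6.3. Lifting and conclusion

**Lemma 6.3.1.** *Let $\pi$ be an ordinary RACSDC representation whose residual image is good. Let $\lambda$ be any conjugate self-dual dominant weight. Over some solvable CM extension, $\bar r_\pi$ has an ordinary automorphic lift of weight $\lambda$ and level one.*

*Proof.* This combines Hida theory with the base change method of [SW01]. After solvable base change, $\pi$ descends to a definite unitary group and has Iwahori-fixed vectors. We may also assume that the places above $p$ and the ramified places are split. We may assume further that each ramified $w\nmid p$ has $Nw\equiv1$ modulo a power of $p$ exceeding $N$.

Take the level at $p$ to be unipotent modulo a high power of $p$, so that all stabilizers are trivial. The space of ordinary forms modulo $p$ does not depend on the weight, or on nebentypus characters of $p$-power order [Ger19, §2].

So there is a congruent ordinary form of weight $\lambda$ whose nebentypus has $N$ distinct components at each ramified place and above $p$. All its monodromy operators vanish. A further solvable base change makes it unramified. ∎

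**Proposition 6.3.2.** *Each $\bar r_L|_{G_K}$ comes from an RACSDC representation of $\mathrm{GL}_N(\mathbb A_K)$ of level one, whose weight is bounded independently of $L$.*

*Proof.* Choose a place $v$ of $K$ above each $p$-adic place of $K^+$. By [EG23, Theorem 6.4.4] and its proof, the triangular representation $\bar r_L|_{G_{K_v}}$ has an ordinary crystalline lift $\rho_v$ with regular Hodge–Tate weights bounded in terms of $N$ and $p$. These lifts determine a weight $\lambda$.

Let $R_K$ classify the polarized deformations of $\bar r_L|_{G_K}$ that are unramified outside $p$ and lie on the crystalline components of the $\rho_v$. Since $\zeta_p\notin K$, we have $\dim R_K\ge1$ by [BLGGT14, Proposition 1.5.1].

We now use [BLGGT14, Theorem 3.1.2]. It applies to any symplectic mod $p$ representation with multiplier $\bar\varepsilon^{1-N}$, for any odd $p$. It shows that $\bar r_L$ becomes ordinarily automorphic over a totally real Galois extension, which may be chosen disjoint from any given field.

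Apply Lemma 6.3.1 and make a further solvable extension. We obtain a Galois CM extension $E/K$, satisfying the hypotheses of 2.2, and an ordinary $\pi$ over $E$ of weight $\lambda$ and level one that lifts $\bar r_L|_{G_E}$. The residual image is still good. We may assume that $\bar r_L|_{G_E}$ is trivial at the places above $p$.

Two ordinary crystalline lifts of the trivial representation with the same weights lie on the same component. Indeed, each is connected to the sum of its graded pieces [BLGGT14, §1.4]. So restriction gives a map $R\to R_K$ from the ring $R$ of Theorem 2.2.1. This map is finite by [BLGGT14, Lemma 1.2.3].

Hence $R_K$ is finite over $\mathcal O$. Since it has dimension at least one, it has a $\overline{\mathbb Q}_p$-point $r$. By Theorem 2.2.1, $r|_{G_E}$ is automorphic. By Theorem 1.0.4, so is $r$. Local–global compatibility gives the weight and the level. ∎

There are only finitely many cuspidal representations of $\mathrm{GL}_N(\mathbb A_K)$ of level one and bounded weight. So the groups $\bar r_L(G_K)$ have bounded order. But $\mathcal S_L$ is a composition factor of $\bar r_L(G_K)$, and $|\mathcal S_L|$ is unbounded. This contradiction proves Theorem 1.0.2. ∎

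Part (1) of Corollary 1.0.3 follows by applying the theorem to the adjoint representation. In part (2), the reductions have bounded conductor.

## References

- [AC14] P. Allen, F. Calegari, *Finiteness of unramified deformation rings*, Algebra Number Theory 8 (2014).
- [All16] P. Allen, *Deformations of polarized automorphic Galois representations and adjoint Selmer groups*, Duke Math. J. 165 (2016).
- [Ato17] H. Atobe, *On the uniqueness of generic representations in an L-packet*, IMRN (2017).
- [BAS09] A. Ben-Artzi, D. Soudry, *L-functions for $\mathrm U_m\times R_{E/F}\mathrm{GL}_n$ ($n\le[m/2]$)*, Contemp. Math. 488 (2009).
- [BLGGT14] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).
- [BNP06] C. Bendel, D. Nakano, C. Pillen, *Extensions for finite groups of Lie type II: filtering the truncated induction functor*, Contemp. Math. 413 (2006).
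- [Cal11] F. Calegari, *Even Galois representations and the Fontaine–Mazur conjecture*, Invent. Math. 185 (2011).
- [Car12] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012).
- [Car14] A. Caraiani, *Monodromy and local-global compatibility for $l=p$*, Algebra Number Theory 8 (2014).
- [CHT08] L. Clozel, M. Harris, R. Taylor, *Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations*, Publ. Math. IHÉS 108 (2008).
- [CL99] L. Clozel, J.-P. Labesse, *Changement de base pour les représentations cohomologiques de certains groupes unitaires*, Astérisque 257 (1999).
- [Clo90] L. Clozel, *Motifs et formes automorphes*, in Automorphic forms, Shimura varieties, and L-functions I (1990).
- [CPS94] J. Cogdell, I. Piatetski-Shapiro, *Converse theorems for $\mathrm{GL}_n$*, Publ. Math. IHÉS 79 (1994).
- [CW23] Y. Cheng, C.-J. Wang, *On gamma factors of generic representations of $\mathrm U_{2n+1}\times\mathrm{Res}_{E/F}\mathrm{GL}_r$*, arXiv:2311.15323.
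- [Die15] L. Dieulefait, *Automorphy of $\mathrm{Symm}^5(\mathrm{GL}(2))$ and base change*, J. Math. Pures Appl. 104 (2015).
- [EG23] M. Emerton, T. Gee, *Moduli stacks of étale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts*, Ann. of Math. Studies 215 (2023).
- [FM95] J.-M. Fontaine, B. Mazur, *Geometric Galois representations*, in Elliptic curves, modular forms, & Fermat's last theorem (1995).
- [Ger19] D. Geraghty, *Modularity lifting theorems for ordinary Galois representations*, Math. Ann. 373 (2019).
- [HL04] M. Harris, J.-P. Labesse, *Conditional base change for unitary groups*, Asian J. Math. 8 (2004).
- [Kha00] C. Khare, *Conjectures on finiteness of mod $p$ Galois representations*, J. Ramanujan Math. Soc. 15 (2000).
- [Kis08] M. Kisin, *Potentially semi-stable deformation rings*, J. Amer. Math. Soc. 21 (2008).
- [KK04] H. Kim, M. Krishnamurthy, *Base change lift for odd unitary groups*, in Functional analysis VIII (2004).
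- [KLS08] C. Khare, M. Larsen, G. Savin, *Functoriality and the inverse Galois problem*, Compos. Math. 144 (2008); corrected version arXiv:math/0610860.
- [Kne54] M. Kneser, *Zur Theorie der Kristallgitter*, Math. Ann. 127 (1954).
- [KW09] C. Khare, J.-P. Wintenberger, *Serre's modularity conjecture I, II*, Invent. Math. 178 (2009).
- [Lab11] J.-P. Labesse, *Changement de base CM et séries discrètes*, in On the stabilization of the trace formula (2011).
- [LLHLM23] D. Le, B. V. Le Hung, B. Levin, S. Morra, *Local models for Galois deformation rings and applications*, Invent. Math. 231 (2023).
- [LP11] M. Larsen, R. Pink, *Finite subgroups of algebraic groups*, J. Amer. Math. Soc. 24 (2011).
- [Luo26] Y. Luo, *On the finiteness of geometric representations for varieties over finite fields*, arXiv:2606.31341.
- [Maz77] B. Mazur, *Modular curves and the Eisenstein ideal*, Publ. Math. IHÉS 47 (1977).
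- [Mil77] D. Miličić, *Asymptotic behavior of matrix coefficients of the discrete series*, Duke Math. J. 44 (1977).
- [Moe07] C. Mœglin, *Classification et changement de base pour les séries discrètes des groupes unitaires $p$-adiques*, Pacific J. Math. 233 (2007).
- [Mok15] C. P. Mok, *Endoscopic classification of representations of quasi-split unitary groups*, Mem. Amer. Math. Soc. 235 (2015).
- [Moo00] H. Moon, *Finiteness results on certain mod $p$ Galois representations*, J. Number Theory 84 (2000).
- [MT01] H. Moon, Y. Taguchi, *Mod $p$ Galois representations of solvable image*, Proc. Amer. Math. Soc. 129 (2001).
- [MW95] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge (1995).
- [Pan22] L. Pan, *The Fontaine–Mazur conjecture in the residually reducible case*, J. Amer. Math. Soc. 35 (2022).
- [Sin93] P. Sin, *Extensions of simple modules for $G_2(3^n)$ and ${}^2G_2(3^m)$*, Proc. London Math. Soc. 66 (1993).
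- [Ste68] R. Steinberg, *Lectures on Chevalley groups*, Yale (1968).
- [SW01] C. Skinner, A. Wiles, *Base change and a problem of Serre*, Duke Math. J. 107 (2001).
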